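\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\co}{\colon\thinspace}
\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\theoremstyle{definition}
\newtheorem{para}{}[section]
\newtheorem{dfn}[para]{Definition}

\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}
\newtheorem*{thm1}{Theorem}
\newtheorem*{SmallThm}{Theorem \ref{small carrier}}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand\SmallCarrier{Let $g$ and $h$ be endomorphisms of a free group $F$ of rank $n$, let $k\geq 0$, and suppose $w\in E_{n+k}$. Then for some $r\leq n$, the $r+1$ elements $g^{n-r}(w),\ldots,g^{n}(w)$ lie in a subgroup of $E_k$ of rank at most $r$.}

\begin{document}

\title{Explicit coincidence bounds for iterated morphisms}
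\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ and $h$ be endomorphisms of the free monoid on $n$ letters, and let $w$ be a word. We prove that the sequences $(g^i(w))$ and $(h^i(w))$ are equal as soon as their first $2n$ terms are. This is the $2n$-conjecture for D0L systems. We also show that $2n$ cannot be replaced by $2n-5$, and deduce that D0L sequence equivalence is decidable in polynomial time. The proof rests on a fact about free groups: if the sequences agree for $n+k$ steps, then for some $r\leq n$ there are $r+1$ consecutive terms in a subgroup of rank at most $r$ on which $g^i=h^i$ for all $i\leq k$.
\end{abstract}
\maketitle

A \textit{D0L sequence} over a finite alphabet $\Sigma$ is the orbit $w,g(w),g^2(w),\ldots$ of a word $w\in\Sigma^*$ under an endomorphism $g$ of the free monoid $\Sigma^*$. We determine, up to an additive constant, how long two such sequences can agree without being equal.

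\begin{thm}\label{main}
Let $\Sigma$ have $n\geq 1$ letters, let $g,h\co\Sigma^*\to\Sigma^*$ be endomorphisms, and let $w\in\Sigma^*$. If $g^i(w)=h^i(w)$ for $0\leq i<2n$, then $g^i(w)=h^i(w)$ for every $i\geq 0$.
\end{thm}

The morphisms are arbitrary: they may erase letters and need not be injective. This statement is known as the \textit{$2n$-conjecture}. It goes back to Salomaa \cite{Salomaa}; see also \cite{HK}. Its bound is very nearly the best possible.

\begin{prop}\label{long}
For each $n\geq 5$ there are $g$, $h$ and $w$, over an alphabet of $n$ letters, such that $g^i(w)=h^i(w)$ for $0\leq i<2n-5$ but not for $i=2n-5$.
\end{prop}

Although the words in Theorem \ref{main} can be exponentially long, they have short descriptions. This gives:

\begin{cor}\label{polytime}
There is a polynomial-time algorithm that takes an alphabet, two endomorphisms and two words, and decides whether the resulting D0L sequences are equal.
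\end{cor}

Culik and Fri\v{s} \cite{CF} proved that equality of D0L sequences is decidable. Ehrenfeucht and Rozenberg gave a second proof \cite{ER1} and then a bound on the number of terms to be compared \cite{ER2}, which depends on the morphisms. Karhum\"aki \cite{Kar} proved the $2n$-conjecture for $n=2$, where it is sharp. Bounds in terms of $n$ for special classes of morphisms are due to Honkala, for instance in \cite{Honkala}. Ruohonen \cite{Ruo1,Ruo2} approached the general case through zeros of linear recurrences, and proved Corollary \ref{polytime} for each fixed alphabet. As far as we know, no polynomial bound in $n$ was available in general, the conjecture was open for every $n\geq 3$, and the best lower bound was about $3n/2$ (see \cite{HK}).

The nested sequence in our proof is modeled on one from $3$-manifold topology. Let $S$ be a connected, two-sided incompressible surface in a closed, orientable hyperbolic $3$-manifold, neither a fiber nor a semi-fiber. DeBlois \cite{DeBlois} showed that a reduced homotopy between essential curves of $S$ can pass through $S$ only a number of times linear in the genus. He considers the smallest subsurfaces carrying the homotopies of length $k$, which form a nested sequence, and makes two counts. Euler characteristic controls the large parts of these subsurfaces. A second count controls their annuli, which Euler characteristic does not see. If the homotopies outlast both counts, then they repeat forever.

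For us, repeating forever is the desired conclusion. Extend $g$ and $h$ to the free group $F$ on $\Sigma$. Say that $x\in F$ has a \textit{coincidence of length $k$} if $g^i(x)=h^i(x)$ for all $i\leq k$. The elements with this property form a subgroup $E_k$, and
$$F=E_0\geq E_1\geq E_2\geq\cdots.$$
Our first count uses rank, and it costs $n$ steps:

\begin{SmallThm}\SmallCarrier\end{SmallThm}

The second count takes place in the abelianization and costs $n-1$ more. Section \ref{proof} carries it out and deduces Theorem \ref{main}. Section \ref{homotopies} explains the comparison with homotopies, and why two counts are needed. In Section \ref{carriers} we construct smallest carriers for subgroups of $F$. This is where we use two deep results, Jaikin-Zapirain's theorem that compressed subgroups are inert \cite{JZ} and the Bestvina--Handel bound on fixed subgroups \cite{BH}. Theorem \ref{small carrier} is proved in Section \ref{shrinking}, and Proposition \ref{long} in Section \ref{examples}.

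\subsection*{Credits} We take the idea of a nested sequence from \cite{DeBlois}, but none of its theorems. That paper in turn develops the ``veg-o-matic'' argument of Cooper--Long \cite{CL}, Li \cite{Li}, Walsh \cite{Walsh} and Boyer--Culler--Shalen--Zhang \cite{BCSZ}. The metabelian representation of words in Section \ref{proof} is classical. It was applied to equations between morphisms by Albert--Lawrence \cite{AL}, and to iterated morphisms by Ruohonen \cite{Ruo1}. Logan \cite{Logan} studied equalizers by means of inertia and fixed subgroups. Proposition \ref{stable} is in the spirit of the simplification of morphisms in \cite{ER1} and of the stable image of Imrich--Turner \cite{IT}.

\section{Proof of the main theorem}\label{proof}

Here we deduce Theorem \ref{main} from Theorem \ref{small carrier} by linear algebra, first over $\Q$ and then over a field of rational functions.

Write $\Sigma=\{a_1,\ldots,a_n\}$, and let $\pi\co F\to\Z^n$ be the abelianization, so that $\pi(a_j)$ is the standard basis vector $e_j$. Let $M$ and $M'$ be the integer matrices with $\pi\circ g=M\pi$ and $\pi\circ h=M'\pi$. Put
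$$L_k=\{v\in\Q^n\,:\,(M-M')M^jv=0\ \text{ for }0\leq j<k\},\qquad L=\bigcap_k L_k.$$

\begin{lemma}\label{abelian}
We have $\pi(E_k)\subset L_k$ for every $k$. Moreover $L=L_n$, and if $L\neq 0$ then $L=L_{n-1}$.
\end{lemma}

\begin{proof}
If $x\in E_k$ and $j<k$, then $g(g^j(x))=h^{j+1}(x)=h(g^j(x))$. Applying $\pi$ gives the first assertion. Since $L_{k+1}=L_1\cap M^{-1}(L_k)$, the decreasing sequence $L_0\supset L_1\supset\cdots$ is constant from its first repetition on. It therefore reaches $L$ in at most $n-\dim L$ steps.
\end{proof}

\begin{dfn}\label{cocycle}
Let $U$ be a group, $K$ a field and $\chi\co U\to K^{\times}$ a homomorphism. A \textit{$\chi$-cocycle} is a map $\delta$ from $U$ to a $K$-vector space such that $\delta(xy)=\delta(x)+\chi(x)\delta(y)$ for all $x,y\in U$.
\end{dfn}

When $U$ is free, each assignment of values to a basis extends to exactly one $\chi$-cocycle. Let $\mathcal{K}=\Q(X_1,\ldots,X_n)$, and for $v\in\Z^n$ write $X^v=X_1^{v_1}\cdots X_n^{v_n}$. Define $\partial\co F\to\mathcal{K}^n$ to be the cocycle for $x\mapsto X^{\pi(x)}$ with $\partial(a_j)=e_j$.

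\begin{lemma}\label{faithful}
The map $\partial$ is injective on $\Sigma^*$.
\end{lemma}

\begin{proof}
For $u=a_{j_1}\cdots a_{j_l}$ we have $\partial(u)=\sum_{t=1}^{l}X^{\pi(a_{j_1}\cdots a_{j_{t-1}})}e_{j_t}$. The $t$-th term is the only one of total degree $t-1$, and it determines the $t$-th letter of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $w$ is not the empty word. Set $w_t=g^t(w)$ and
$$\varepsilon_t=\partial(g(w_t))-\partial(h(w_t)).$$
By hypothesis $w\in E_{2n-1}$, so $\varepsilon_t=0$ for $t\leq 2n-2$. We will show that $\varepsilon_t=0$ for all $t$. Lemma \ref{faithful} then gives $g(w_t)=h(w_t)$ for all $t$, and $h^t(w)=w_t$ follows by induction.

Apply Theorem \ref{small carrier} with $k=n-1$. It provides $r\leq n$ and a subgroup $U\leq E_{n-1}$, with basis $y_1,\ldots,y_l$ for some $l\leq r$, that contains $w_{n-r},\ldots,w_n$. The vector $\pi(w)$ is non-zero and lies in $L_{2n-1}=L$. So $L=L_{n-1}$ by Lemma \ref{abelian}, and hence $\pi(U)\subset L$.

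For $s\geq 0$ and $x\in U$, define
$$\delta_s(x)=\partial\bigl(g(g^s(x))\bigr)-\partial\bigl(h(g^s(x))\bigr).$$
Because $\pi(x)\in L$, the elements $g(g^s(x))$ and $h(g^s(x))$ have the same image $M^{s+1}\pi(x)$ in $\Z^n$. The two terms of $\delta_s$ are thus cocycles for the same homomorphism
$$\chi_s\co U\to\mathcal{K}^{\times},\qquad \chi_s(x)=X^{M^{s+1}\pi(x)}.$$
So $\delta_s$ is a $\chi_s$-cocycle. Note that $\delta_s(w_i)=\varepsilon_{i+s}$ for $n-r\leq i\leq n$.

The homomorphisms $\chi_s$ with $s\geq n-1$ differ only by field embeddings. To see this, let $\Lambda=M^n\Z^n$, and let $K\subset\mathcal{K}$ be the subfield generated by the $X^v$ with $v\in\Lambda$. It is the field of fractions of the group ring $\Z[\Lambda]$, and $\chi=\chi_{n-1}$ takes its values in $K$. For $s\geq n-1$ we have $\ker M^{s+1}=\ker M^n$, so $M^{s+1-n}$ is injective on $\Lambda$. Hence there is a field embedding $\iota_s\co K\to\mathcal{K}$ with $\iota_s(X^v)=X^{M^{s+1-n}v}$ for $v\in\Lambda$. It satisfies $\iota_s\circ\chi=\chi_s$.

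Let $D=(D_1,\ldots,D_l)\co U\to K^l$ be the $\chi$-cocycle that takes $y_1,\ldots,y_l$ to the standard basis. For $s\geq n-1$ and $x\in U$ we have
\begin{equation}\label{universal}
\delta_s(x)=\sum_{j=1}^{l}\iota_s(D_j(x))\,\delta_s(y_j),
\end{equation}
since the two sides are $\chi_s$-cocycles that agree on a basis.

The $r+1$ vectors $D(w_{n-r}),\ldots,D(w_n)$ lie in a space of dimension $l\leq r$. So for some $m$ with $n-r\leq m\leq n$ there are $c_i\in K$ such that
$$D(w_m)=\sum_{n-r\leq i<m}c_i\,D(w_i),$$
where the sum may be empty. Substituting in (\ref{universal}) yields
\begin{equation}\label{recurrence}
\varepsilon_{m+s}=\sum_{n-r\leq i<m}\iota_s(c_i)\,\varepsilon_{i+s}\qquad\text{for all }s\geq n-1.
\end{equation}
If $t\geq 2n-1$, then $s=t-m$ is at least $n-1$, and (\ref{recurrence}) expresses $\varepsilon_t$ linearly in terms of its predecessors. By induction every $\varepsilon_t$ vanishes.
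\end{proof}

\begin{proof}[Proof of Corollary \ref{polytime}]
First check that the two initial words are equal, say to $w$. Introduce a symbol $A_{i,a}$ for each $a\in\Sigma$ and $0\leq i<2n$, with the rules $A_{0,a}\to a$ and $A_{i+1,a}\to A_{i,b_1}\cdots A_{i,b_t}$, where $g(a)=b_1\cdots b_t$. Then $A_{i,a}$ generates only the word $g^i(a)$. For each $i<2n$ this gives a straight-line program of polynomial size for $g^i(w)$, that is, a context-free grammar generating that word alone. The same applies to $h^i(w)$. Plandowski \cite{Plandowski} proved that equality of the words generated by two straight-line programs is decidable in polynomial time. By Theorem \ref{main}, $2n$ such tests suffice.
\end{proof}

\section{Coincidences and homotopies}\label{homotopies}

In this section and the next two, $g$ and $h$ are arbitrary endomorphisms of a free group $F$ of rank $n$. The subgroup $E_1$ is their equalizer, and it determines the other $E_k$.

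\begin{lemma}\label{recursion}
An element $x$ lies in $E_k$ if and only if $g^j(x)\in E_1$ for $0\leq j<k$. In particular, $E_{k+1}=E_1\cap g^{-1}(E_k)$.
\end{lemma}

\begin{proof}
If $g^j(x)=h^j(x)$, then $h^{j+1}(x)=h(g^j(x))$. This equals $g^{j+1}(x)$ exactly when $g^j(x)\in E_1$. Now use induction on $j$.
\end{proof}

The remaining comments in this section are motivation only. Realize $g$ and $h$ by self-maps of a rose $R$, and attach both mapping cylinders to $R$ along both of their ends. A loop representing $x\in E_k$ can be pushed $k$ times through the cylinder of $g$, and then pulled back $k$ times through the cylinder of $h$, returning to where it began. A long coincidence is thus a long homotopy, with $R$ in the role of the surface $S$. Lemma \ref{recursion} is the analogue of the recursion by which the subsurfaces of \cite{BCSZ,DeBlois} are built.

There are two obstacles to running the topological argument on the $E_k$ themselves. First, they need not be finitely generated. If $n\geq 2$ and $g\neq h$ both map into one cyclic subgroup, then $E_1$ is the kernel of a map onto $\Z$. We therefore work with the smallest subgroup of least rank that carries a given stretch of the orbit.

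Second, rank does not detect twisting along an annulus. Take $F=\langle a,b\rangle$, let $g$ be the identity, and let $h(a)=a$ and $h(b)=ba$. Then $E_1=\langle a,bab^{-1}\rangle$ is a proper subgroup of $F$ of the same rank. The loss is visible in the abelianization, which is why Lemma \ref{abelian} serves as the second count. The examples of Section \ref{examples} are built from a twist of this kind.

\section{Carriers and their intersections}\label{carriers}

We now set up a substitute for the essential intersection of subsurfaces.

\begin{dfn}\label{carrier def}
For a finitely generated subgroup $V\leq F$, let $\rho(V)$ be the least rank of a subgroup of $F$ containing $V$. A \textit{carrier} of $V$ is a subgroup of rank $\rho(V)$ that contains $V$.

A finitely generated subgroup $A\leq F$ is \textit{compressed} if $\rho(A)=\rk A$. It is \textit{inert} if $\rk(A\cap B)\leq\rk B$ for every finitely generated $B\leq F$.
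\end{dfn}

Every carrier is compressed, since a subgroup that contains it also contains $V$. The notions of compression and inertia are due to Dicks and Ventura \cite{DV}, whose question about them is answered by the first of the two theorems we need.

\begin{thm1}[Jaikin-Zapirain, \cite{JZ}]
A finitely generated compressed subgroup of a free group of finite rank is inert.
\end{thm1}

\begin{thm1}[Bestvina--Handel, \cite{BH}]
The subgroup fixed by an automorphism of a free group of finite rank $r$ has rank at most $r$.
\end{thm1}

\begin{prop}\label{smallest}
Each finitely generated $V\leq F$ has a carrier $c(V)$ that is contained in all of its carriers. In fact $c(V)$ is contained in every compressed subgroup that contains $V$.
\end{prop}

\begin{proof}
We first recall Takahasi's argument \cite{Takahasi}, in the language of Stallings graphs \cite{Stallings}, to see that $V$ has finitely many carriers. For a carrier $C$, the based core graph of $V$ maps to that of $C$. The fundamental group of the image is a free factor of $C$ containing $V$. It cannot have smaller rank than $C$, so it equals $C$, and the map is onto. Hence the core graph of $C$ has no more edges than that of $V$. There are only finitely many such labeled graphs.

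Now let $C$ be a carrier of $V$, and let $A$ be a compressed subgroup containing $V$. By Jaikin-Zapirain's theorem, $\rk(A\cap C)\leq\rk C=\rho(V)$. As $A\cap C$ contains $V$, it is again a carrier. In particular, the carriers of $V$ are closed under intersection. Let $c(V)$ be the intersection of them all. Taking $C=c(V)$ above shows that $A\cap c(V)=c(V)$.
\end{proof}

Smallest carriers are natural with respect to maps that do not lower $\rho$.

\begin{lemma}\label{natural}
For an endomorphism $f$ of $F$ and a finitely generated $V\leq F$, we have $\rho(f(V))\leq\rho(V)$. If equality holds, then $f$ maps $c(V)$ isomorphically onto $c(f(V))$.
\end{lemma}

\begin{proof}
The group $f(c(V))$ contains $f(V)$ and has rank at most $\rho(V)$. This gives the inequality. In the case of equality, $f(c(V))$ is a carrier of $f(V)$ with the same rank as $c(V)$. Free groups of finite rank are Hopfian, so $f$ is injective on $c(V)$. Also $c(f(V))\leq f(c(V))$ by Proposition \ref{smallest}. The preimage of $c(f(V))$ in $c(V)$ contains $V$ and has rank $\rho(V)$. It is therefore a carrier of $V$, and so is all of $c(V)$.
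\end{proof}

The next result lets a coincidence spread from a subgroup to its smallest carrier.

\begin{prop}\label{spread}
Suppose $V\leq E_1$ is finitely generated and $\rho(g(V))=\rho(V)$. Then $c(V)\leq E_1$.
\end{prop}

\begin{proof}
Since $g(V)=h(V)$, Lemma \ref{natural} applies to both $g$ and $h$. Each maps $c(V)$ isomorphically onto the same group $c(g(V))$. Hence
$$\phi=\bigl(h|_{c(V)}\bigr)^{-1}\circ g|_{c(V)}$$
is an automorphism of $c(V)$, and it fixes $V$ pointwise. By the Bestvina--Handel theorem, its fixed subgroup has rank at most $\rho(V)$. That subgroup is then a carrier of $V$ inside $c(V)$, so it equals $c(V)$. Thus $g=h$ on $c(V)$.
\end{proof}

\begin{remark}
It matters that the carrier is the smallest one. In the twist of Section \ref{homotopies}, $F$ is a carrier of $\langle a,bab^{-1}\rangle$, but $g\neq h$.
\end{remark}

\section{Long coincidences have small carriers}\label{shrinking}

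We can now prove the result used in Section \ref{proof}.

\begin{thm}\label{small carrier}\SmallCarrier\end{thm}

To apply Proposition \ref{spread} repeatedly, we must reach a part of $F$ where $g$ never lowers $\rho$. Each step spent getting there reduces the rank by at least one.

\begin{prop}\label{stable}
There are $r\leq n$ and a subgroup $A\leq F$ of rank $r$, containing $g^{n-r}(F)$, such that $\rho(g^j(V))=\rho(V)$ for every finitely generated $V\leq A$ and every $j\geq 0$.
\end{prop}

\begin{proof}
Let $r_i=\rho(g^i(F))$. Then $r_0=n$, and the sequence $(r_i)$ is non-increasing by Lemma \ref{natural}. Let $i$ be the first index with $r_{i+1}=r_i$, and put $r=r_i$. The sequence decreases strictly before this point, so $i\leq n-r$. Define
$$A=c(g^i(F)),\qquad A'=c(g^{i+1}(F)).$$
Then $A$ has rank $r$ and contains $g^{n-r}(F)$. By Lemma \ref{natural}, $g$ maps $A$ isomorphically onto $A'$. Since $A$ is compressed and contains $g^{i+1}(F)$, Proposition \ref{smallest} gives $A'\leq A$.

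Let $V\leq A$ be finitely generated. The compressed subgroup $A'$ contains $g(V)$, so it contains $c(g(V))$. The preimage of $c(g(V))$ under the isomorphism $g\co A\to A'$ contains $V$ and has rank $\rho(g(V))$. Hence $\rho(V)\leq\rho(g(V))$, and Lemma \ref{natural} gives equality. Finally $g(V)\leq A'\leq A$, so the argument can be iterated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{small carrier}]
Take $r$ and $A$ from Proposition \ref{stable}. Write $w_t=g^t(w)$, and let
$$V=\langle w_{n-r},\ldots,w_n\rangle,\qquad U=c(V).$$
Since $V\leq g^{n-r}(F)\leq A$, we have $\rk U=\rho(V)\leq r$. It remains to show that $U\leq E_k$.

Fix $j$ with $0\leq j<k$. The group $g^j(V)$ is generated by $w_{n-r+j},\ldots,w_{n+j}$. All of these indices are less than $n+k$, so $g^j(V)\leq E_1$ by Lemma \ref{recursion}. Proposition \ref{stable} gives
$$\rho(g^{j+1}(V))=\rho(g^j(V))=\rho(V).$$
By the first equality and Proposition \ref{spread}, $c(g^j(V))\leq E_1$. By the second equality and Lemma \ref{natural}, $c(g^j(V))=g^j(U)$. Thus $g^j(U)\leq E_1$ for all $j<k$, and Lemma \ref{recursion} shows that $U\leq E_k$.
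\end{proof}

\section{Coincidences can be long}\label{examples}

In the examples below, each word has a number of slots, and the contents of the slots move around a cycle of length $d=n-3$. The morphisms $g$ and $h$ differ by a twist that tests one slot. The contents pass the test during two turns of the cycle and fail at the start of the third.

\begin{proof}[Proof of Proposition \ref{long}]
Let $d=n-3\geq 2$ and $\Sigma=\{x_0,\ldots,x_d,p,q\}$. Write $1$ for the empty word. Define an endomorphism $f$ of $\{p,q\}^*$ by $f(p)=p$ and $f(q)=qp$, and put $z=p^dqp^d$. Let $g$ and $h$ both restrict to $f$ on $\{p,q\}^*$, and set
\begin{align*}
g(x_0)&=x_0x_1\cdots x_{d-1}, & h(x_0)&=x_0x_1\cdots x_{d-1}\,z,\\
g(x_1)&=z\,q\,x_dx_0, & h(x_1)&=q\,x_dx_0,\\
g(x_j)&=h(x_j)=x_{j-1}\quad(2\leq j<d), & g(x_d)&=h(x_d)=x_{d-1}x_d.
\end{align*}

For $\gamma_1,\ldots,\gamma_d\in\{p,q\}^*$, call the word
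$$[\gamma_1,\ldots,\gamma_d]=x_0\gamma_1x_1\gamma_2x_2\cdots\gamma_dx_d$$
a \textit{block}, with \textit{entries} $\gamma_j$. Substitution gives
\begin{align*}
g[\gamma_1,\ldots,\gamma_d]&=[1,\ldots,1,f(\gamma_1)zq]\;[f(\gamma_2),\ldots,f(\gamma_d),1],\\
h[\gamma_1,\ldots,\gamma_d]&=[1,\ldots,1,zf(\gamma_1)q]\;[f(\gamma_2),\ldots,f(\gamma_d),1].
\end{align*}
These two words have the same length. So $g$ and $h$ agree on a product of blocks if and only if $f(\gamma_1)$ commutes with $z$ for each of its blocks. Since $z$ contains only one $q$, it is not a proper power, and the words that commute with $z$ are its powers.

Let $w=[1,\ldots,1]$. Each $w_i=g^i(w)$ is a product of blocks. Let $S_i$ be the set of their first entries. Under $g$, an entry in position $j>1$ moves to position $j-1$ and has $f$ applied to it. An entry $\gamma$ in position $1$ moves to position $d$ and becomes $f(\gamma)zq$. All other new entries are empty. Therefore $S_i=\{1\}$ for $i<d$, and
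$$S_i=\{1\}\cup\{f^{d-1}(f(\gamma)zq)\,:\,\gamma\in S_{i-d}\}\qquad\text{for }i\geq d.$$

Now $zq=(p^dq)^2$ and $f^d(p^dq)=z$, so $f^d(zq)=z^2$. It follows that $f(S_i)=\{1,z^2\}$ for $d\leq i<2d$. Hence $g(w_i)=h(w_i)$ for all $i<2d$. On the other hand, $f(S_{2d})$ contains
$$f^d(z^3q)=p^d\,q\,p^{3d}\,q\,p^{3d}\,q\,p^{2d}\,q\,p^d.$$
This is not a power of $z$, because consecutive letters $q$ in a power of $z$ are separated by $p^{2d}$. So $g(w_{2d})\neq h(w_{2d})$.

By Lemma \ref{recursion}, $g^i(w)=h^i(w)$ for $i\leq 2d$ but not for $i=2d+1=2n-5$.
\end{proof}

For $n\geq 5$, the least number of terms that always suffices thus lies between $2n-4$ and $2n$. We have not determined its exact value.

\end{document}
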